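\documentclass[12pt]{article}
\usepackage[textwidth=500pt,textheight=650pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ta}{\tilde a}
\newcommand{\xx}{{\sf x}}
\newcommand{\yy}{{\sf y}}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Three-dimensional tricritical spins and polymers:\\
sharp decay, susceptibility, and first-order transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the weakly coupled $n$-component $|\varphi|^6$ model on $\Z^3$, and the
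polymer model which is its $n=0$ case. Bauerschmidt, Lohmann and Slade
constructed a candidate tricritical point, and proved that the limit of the
two-point function along one particular curve decays as
$|x|^{-1}(1+O(1/\log|x|))$. We show that this limit is the two-point function at
the point itself, and that the relative error is asymptotic to
$\frac{(n+2)(n+4)}{48(3n+22)^2}\frac{1}{\log|x|}$. We prove their conjecture on
the divergence of the susceptibility and specific heat along a half plane of
directions. For $n\ge1$, we prove that the magnetisation obeys Landau's equation
of state, with logarithmic corrections, asymptotically in a full neighbourhood
of the point. It follows that the point is a limit of first-order transitions.
\end{abstract}

\section{Introduction and main results}

A phase transition can change from continuous to discontinuous as a second
parameter is varied. The place where this happens is a \emph{tricritical point}.
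For a polymer it is the \emph{theta point}. The upper critical dimension for this
phenomenon is three, so on $\Z^3$ Landau theory is predicted to be correct up to
logarithms \cite{WR73,SAS75,Dup82}.

Bauerschmidt, Lohmann and Slade \cite{BLS} used the renormalisation group (RG) to
find a point at which the two-point function has Gaussian decay. Their analysis is
confined to a single curve leading to that point. They asked what happens along
other directions, made a conjecture about the susceptibility and specific heat,
and left open whether the point is tricritical in the thermodynamic sense. In this
paper, we sharpen their theorem, prove their conjecture, and establish the
first-order part of the phase diagram for spins.

\subsection{$|\varphi|^6$ model}

Let $L$ be a large even integer, $\Lambda=\Lambda_N=\Z^3/L^N\Z^3$, and let
$\Delta$ be the nearest-neighbour Laplacian. For $n\ge1$ and
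$\varphi:\Lambda\to\R^n$, let $\tau_x=\frac12|\varphi_x|^2$. Fix $a>0$ and a unit
vector $e\in\R^n$. The Gibbs measure $\langle\cdot\rangle$ is proportional to
\begin{equation}\label{gibbs}
 \exp\Big(-\tfrac12(\varphi,-\Delta\varphi)
 -\sum_{x\in\Lambda}(a\tau_x^3+g\tau_x^2+\nu\tau_x-h\,e\cdot\varphi_x)\Big)d\varphi .
\end{equation}
Let $e^{|\Lambda|P_N}$ be the total mass of \eqref{gibbs}. The \emph{pressure}
$P=\lim_NP_N$ exists \cite{LP76}. The \emph{magnetisation} $M(g,\nu,h)$ is the
right derivative of $P$ in $h$, so $M(g,\nu,0)$ is the spontaneous magnetisation.
At $h=0$, the \emph{two-point function} and \emph{susceptibility} are
$G_{N;x}=n^{-1}\langle\varphi_0\cdot\varphi_x\rangle$ and $\chi_N=\sum_xG_{N;x}$.
Their limits, when they exist, are $G_x$ and $\chi$. The \emph{specific heat} is
$c_H=\lim_N\partial_\nu^2P_N$.

\subsection{Polymer model}

Let $X$ be the walk on $\Lambda$ with generator $\Delta$, started at $0$, with
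local times $L_{T,y}$. For $n=0$ we set
\[
 c_{T,N}(x)=E\big(e^{-\sum_y(aL_{T,y}^3+gL_{T,y}^2)}1_{X(T)=x}\big),\qquad
 G_{N;x}=\int_0^\infty c_{T,N}(x)e^{-\nu T}dT,
\]
and $\chi_N=\sum_xG_{N;x}$. We write $c_T(x)$ for the same weight on $\Z^3$.
The function $G_{N;x}$ equals $\langle\bar\phi_0\phi_x\rangle$ in the
supersymmetric version of \eqref{gibbs} \cite[Section~1.3]{BLS}. We use spin
notation throughout, and indicate the changes for $n=0$ where they matter.

\subsection{Main results}

The main theorem of \cite{BLS} provides, for small $a$, a continuous curve
$(g^*(m^2),\nu^*(m^2))$ with endpoint $(g_c,\nu_c)$ at $m=0$, and a constant
$A=1+O(a)$, such that
\begin{equation}\label{bls}
 G^c_x=\lim_{m\downarrow0}\lim_{N\to\infty}G_{N;x}(g^*(m^2),\nu^*(m^2))
 =\frac{A}{4\pi|x|}\Big(1+O\Big(\frac1{\log|x|}\Big)\Big).
\end{equation}
In all our results, $L$ is sufficiently large and $a>0$ is sufficiently small,
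depending only on $n$ and on $(n,L)$ respectively. We take $x\ne0$, and write
$C_{0,0}=(-\Delta_{\Z^3})^{-1}_{0,0}$ and $p_2=\frac{2(n+4)}{3n+22}$.

\begin{theorem}\label{thm:G}
(i) For $n\ge1$, $G_{N;x}(g,\nu)\to G^c_x$ whenever
$(g,\nu,1/N)\to(g_c,\nu_c,0)$, in any manner. For $n=0$ and $g=g_c$,
$\int_0^\infty c_T(x)e^{-\nu_cT}dT=G^c_x$.

\noindent(ii) For $n\ge0$, as $|x|\to\infty$,
\[
 G^c_x=\frac{A}{4\pi|x|}\Big(1+\frac{{\sf c}_n+o(1)}{\log|x|}\Big),\qquad
 {\sf c}_n=\frac{(n+2)(n+4)}{48(3n+22)^2}.
\]
\end{theorem}

Thus the error term in \eqref{bls} has the optimal order, and its coefficient is
independent of $a$. For example, ${\sf c}_0=1/2904$ and ${\sf c}_1=1/2000$.

\begin{theorem}\label{thm:chi}
Let $n\ge0$. There are $\kappa=(n+2)C_{0,0}+O(a)$ and $\rho=1+O(a)$ with the
following property. Let $t=\nu-\nu_c+\kappa(g-g_c)$, and fix any ${\sf K}<\infty$.
If $t>0$ is small and $|g-g_c|\le{\sf K}t$, then $\chi$ and $G_x$ exist and are
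finite, and, uniformly as $t\downarrow0$,
\[
 \chi\sim\frac1{\rho t},\qquad G_x\to G_x^c .
\]
For $n\ge1$, also $M(g,\nu,0)=0$ and
$c_H\sim\frac{n}{16\pi}(A\rho)^{3/2}\,t^{-1/2}$.
\end{theorem}

\begin{theorem}\label{thm:M}
Let $n\ge1$ and $b_3=\pi^2/(6(3n+22)A^3)$. There are $b_2>0$ and a function
$\nu_*(g)=\nu_c-\kappa(g-g_c)+o(|g-g_c|)$, with $\nu_*(g_c)=\nu_c$, such that the
following holds. For $\gamma=g-g_c$, $r=\nu-\nu_*(g)$ and $h\ge0$, not all zero, let
\begin{gather*}
 \Theta=-\log\max\{|\gamma|^{\frac12},|r|^{\frac14},h^{\frac15}\},\qquad
 M_0=\max\{(|\gamma|\Theta^{1-p_2})^{\frac12},(|r|\Theta)^{\frac14},(h\Theta)^{\frac15}\},\\
 \mathcal F(y)=\frac{b_3}{\Theta}\,y^6+\frac{b_2\gamma}{\Theta^{p_2}}\,y^4
 +\frac{\rho r}2\,y^2-hy .
\end{gather*}
As $(\gamma,r,h)\to0$, the magnetisation obeys $M=O(M_0)$ and
$\mathcal F(M)=\min\mathcal F+o(M_0^6/\Theta)$.
\end{theorem}

\begin{cor}\label{cor:M}
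Let $n\ge1$.

\noindent(i) For every $g<g_c$ close to $g_c$, the spontaneous magnetisation is
discontinuous in $\nu$ at a point $\nu_1(g)$. As $g\uparrow g_c$, with
$\Theta_\gamma=\frac12\log|\gamma|^{-1}$, the position of the discontinuity and
the size $\delta M$ of the oscillation there obey
\[
 \nu_1(g)-\nu_*(g)\sim r_\gamma=\frac{b_2^2}{2\rho b_3}\gamma^2\Theta_\gamma^{1-2p_2},
 \qquad
 \delta M\sim M_\gamma=\Big(\frac{b_2}{2b_3}|\gamma|\Theta_\gamma^{1-p_2}\Big)^{1/2}.
\]
(ii) As $t\uparrow0$ with $|g-g_c|\le{\sf K}|t|$,
$M(g,\nu,0)^4\sim\frac{(3n+22)\rho A^3}{4\pi^2}|t|\log|t|^{-1}$.

\noindent(iii) As $h\downarrow0$,
$M(g_c,\nu_c,h)^5\sim\frac{(3n+22)A^3}{5\pi^2}\,h\log h^{-1}$.
\end{cor}

\subsection{Discussion}

\subsubsection{Earlier work}

Theorem~\ref{thm:chi} proves the conjecture in \cite[Section~1.5.1]{BLS}. That
conjecture concerns directions with $\nu+(n+2)C_{0,0}g>0$, and allows the
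threshold for $a$ to depend on the direction. Here one threshold serves for an
entire half plane. For $n\ge1$ the opposite open half plane leads into the ordered
phase, by Corollary~\ref{cor:M}(ii).

Logarithmic corrections at tricritical points were predicted in
\cite{WR73,SAS75}, and for polymers in \cite{Dup82,Dup87}. The constant
${\sf c}_n$ is the one obtained by integrating the perturbative anomalous
dimension along the flow. Rigorous results on tricritical phase diagrams include
\cite{BS20} for polymers on the complete graph, and \cite{GKP} for the existence of
a tricritical point in the Blume--Capel model. The analogue of
Corollary~\ref{cor:M}(iii) for the one-component $\varphi^4$ model on $\Z^4$ is due
to Lohmann \cite{Loh}.

\subsubsection{Method}

We use the RG map of Brydges and Slade \cite{BS5}, as adapted to this model in
\cite[Appendix~B]{BLS}. It is stated in Section~\ref{sec:rg} and is not reproved.
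Off the curve of \cite{BLS}, the flow leaves the domain of the map after finitely
many steps, and the remaining scales need a different treatment.

In the disordered phase we use a cluster expansion. Expansions which follow an RG
analysis appear in \cite{HT87,Loh}, and the differentiation of the flow follows
\cite{BBS-log}. For Theorem~\ref{thm:M} we use no expansion over the remaining
scales, which is why Goldstone modes cause no difficulty. At the exit scale the
model resembles a Kac model \cite{LP66}, and we combine an entropy estimate with
the infrared bound \cite{FSS}. The idea that the infrared bound keeps the
magnetisation near a mean-field minimiser, and so forces a jump, is due to Biskup
and Chayes \cite{BC03}; see also \cite{BCC06}.

\subsubsection{Open problems}

We do not obtain the whole conjectured phase diagram. For $g>g_c$,
Theorem~\ref{thm:M} shows that any jump of $M$ is $o(M_0)$, but not that the
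transition is continuous. Just above $\nu_1(g)$ it gives $M=o(M_0)$, but not $M=0$.
For $n=0$, we do not prove collapse for $g<g_c$, nor Duplantier's predictions for
polymers of fixed length.

\section{The RG map and RG flow}\label{sec:rg}

Constants may depend on $n$, $L$ and the norm parameters, but not on scales, mass
or volume. They are independent of $a$ except in Sections~\ref{sec:pfchi},
\ref{sec:pfM} and \ref{sec:pfGi}, where $a$ is fixed. We write $O_s$ when a
constant also depends on $s$.

\subsection{Covariance decomposition}

Let $j_m$ be the largest integer with $mL^{j_m}\le1$, with $j_0=\infty$. By
\cite[Proposition~A.1]{BLS}, the Green function $C=(-\Delta+m^2)^{-1}$ on $\Z^3$ is
a sum $\sum_{j\ge1}C_j$ of covariances which vanish for $|x-y|\ge\frac12L^j$ and
obey
\begin{equation}\label{Cbd}
 |\nabla^iC_{j;x,y}|\le O\big(L^{-j(1+i)-40(j-j_m)_+}\big).
\end{equation}
Here $\nabla^i$ is any product of $i$ finite differences. For $m>0$ the torus Green
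function is $C_1+\dots+C_{N-1}+C_{N,N}$, and $C_{N,N}$ obeys \eqref{Cbd} if
$N>j_m$. Let $w_j=\sum_{l\le j}C_l$, $C_{>j}=C-w_j$,
$w_j^{(i)}=\sum_xw_{j;0,x}^i$ and $w_j^{(i,**)}=\sum_xx_1^2w_{j;0,x}^i$.

Fix points $\xx,\yy$ with $\yy-\xx=x$, and let $j_x=\lfloor\log_L(2|x|)\rfloor$.
We use polynomials
\[
 V_j=a_j\tau^3+g_j\tau^2+\nu_j\tau+\tfrac12z_j\,\varphi\cdot(-\Delta\varphi)
 -\sum_{v=\xx,\yy}\lambda_{v,j}\sigma_v(e\cdot\varphi)1_v,
\]
where $\sigma_\xx^2=\sigma_\yy^2=0$. For $n=0$ the two observables are
$\bar\phi_\xx$ and $\phi_\yy$. Superscripts $\varnothing,\xx,\yy,\xx\yy$ denote
coefficients of $1,\sigma_\xx,\sigma_\yy,\sigma_\xx\sigma_\yy$, and the first is
called the \emph{bulk}. Rescaling $\varphi$ by $A_m^{1/2}$, for a constant $A_m$
specified below, turns the model into the perturbation of the Gaussian measure by
$Z_0=e^{-V_0(\Lambda)}$, with
\begin{equation}\label{init}
 a_0=A_m^3a,\quad g_0=A_m^2g,\quad \nu_0=A_m\nu-m^2,\quad z_0=A_m-1,\quad
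 \lambda_{v,0}=1 .
\end{equation}
Let $Z_j(\varphi)=\E_{w_j}Z_0(\varphi+\zeta)$ for $j<N$, and define $Z_N$ with the
full torus covariance. Then $G_{N;x}=A_m(\log Z_N(0))^{\xx\yy}$.

\subsection{RG map}

A $j$-\emph{polymer} $X$ is a union of $|X|$ blocks of side $L^j$. Its small-set
neighbourhood $X^\Box$ lies within $7$ blocks of $X$. The RG represents $Z_j$ as
\begin{equation}\label{IK}
 Z_j=e^{-u_j|\Lambda|+q_j\sigma_\xx\sigma_\yy}(I_j\circ K_j)(\Lambda),\qquad
 (I\circ K)(\Lambda)=\sum_XI(\Lambda\setminus X)K(X).
\end{equation}
Here $I_j(X)=\prod_{B\subset X}e^{-V_j(B)}(1+W_j(B))$, with $W_j$ the explicit
quadratic function of $V_j$ from \cite{BBS3,BLS}. The function $K_j$ factorises over
connected components, and its bulk part has the symmetries of the model. Also,
$K_j(X)$ involves only fields and observable points in $X^\Box$. From the
definition of $W$ we need that $W^{\xx\yy}=0$, and that for $j<j_x$,
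\begin{equation}\label{Wx}
 W_j^\xx(\Lambda)=-\lambda_{\xx,j}(w_j\partial)_\xx V_j^\varnothing(\Lambda)
 +c_{\xx,j}\,e\cdot\varphi_\xx,\qquad
 (w\partial)_\xx=\sum_yw_{\xx,y}\,e\cdot\partial_{\varphi_y},
\end{equation}
with $c_{\xx,j}=O(L^{2j}\nu_j\lambda_{\xx,j})$, and similarly for $\yy$.

Let ${\sf b}=6(3n+22)$ and $\beta_j={\sf b}(w_{j+1}^{(3)}-w_j^{(3)})$. Define
$\ta_0=a$ and $\ta_{j+1}=\ta_j-\beta_j\ta_j^2$, with $\beta_j$ evaluated at $m=0$.
Then $\ta_j\asymp a/(1+aj)$ and $\sum_{l\ge j}\ta_l^2=O(\ta_j)$. Let
\[
 \ell_j=\ell_0L^{-j/2},\qquad
 \ell_{\sigma,j}=\ell_{j\wedge j_x}^{-1}2^{(j-j_x)_+}\ta_j .
\]
We write $\|\cdot\|_\varphi$ for the $T_\varphi(\ell_j)$-seminorm of \cite{BS1}. It
is submultiplicative. It controls $16$ derivatives in directions which have size
$\ell_j$ and are smooth on scale $L^j$, as well as all Grassmann derivatives, and it
gives each $\sigma$ the weight $\ell_{\sigma,j}$. For the norm of
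\cite[Appendix~B]{BLS}, a bound $\|K\|_{\mathcal W_j}=O(\ta_j^3)$ means that, for
connected $X$,
\begin{equation}\label{Wnorm}
 \|K(X)\|_\varphi\le O(\ta_j^{3+6\alpha_X})G_j(X,\varphi),\qquad
 \|K(X)\|_{T_\varphi(h_j)}\le O(\ta_j^{1/2+\alpha_X})\tilde G_j(X,\varphi).
\end{equation}
Here $\alpha_X=\alpha(|X|-8)_+$ with a fixed $\alpha\in(0,\frac18)$,
$h_j/\ell_j\asymp\ta_j^{-1/6}$, and $G_j,\tilde G_j$ are the fluctuation-field and
large-field regulators. Couplings are measured by the maximum modulus of $a_j$,
$z_j$, $L^jg_j$, $L^{2j}\nu_j$, $L^{3j}\delta u$,
$\ell_j\ell_{\sigma,j}\lambda$ and $\ell_{\sigma,j}^2\delta q$. Let $\D_j$ be the
complex domain
\[
 |a_j-\ta_j|<\tfrac1{20}\ta_j,\qquad
 L^j|g_j|,\ L^{2j}|\nu_j|,\ |z_j|<C_\D\ta_j,\qquad|\lambda_{v,j}|<C_\D .
\]

\begin{theorem}[{\cite[Section~1.8]{BS5}, \cite[Appendix~B]{BLS}}]\label{thm:step}
Let $C_\D$, $L$, $\ell_0$ be large, in this order. There is $C_0$ such that, for
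small $a$ and $j+1\le\min\{j_m,N-1\}$, there is a holomorphic map
$(V,K)\mapsto(\delta u,\delta q,V_+,K_+)$ on
$\D_j\times\{\|K\|_{\mathcal W_j}<4C_0\ta_j^3\}$ which advances \eqref{IK} by one
scale and has the following properties.

\noindent(i) $(\delta u,\delta q,V_+)={\rm PT}_j(V)+R(V,K)$, where ${\rm PT}_j$ is an
explicit polynomial of degree two with bounded coefficients, and
\begin{gather*}
 \|R\|=O(\ta_j^3),\qquad \|D_VR\|,\ \|D_VK_+\|=O(\ta_j^2),\qquad\|D_KR\|=O(1),\\
 \|K_+(V,0)\|\le C_0\ta_j^3,\qquad\|D_KK_+\|\le\tfrac14 .
\end{gather*}
(ii) The map and its derivatives are continuous in $m^2$. The bulk flow is
autonomous and preserves reality. We have $q_j=0$ for $j<j_x$, $\lambda_j$ is
constant for $j\ge j_x$, and the perturbative part of $\delta q$ is
$\lambda_\xx\lambda_\yy C_{j+1;\xx,\yy}$.

\noindent(iii) For the flow started from $K_0=0$, the couplings do not depend on
$N$, and neither does $K_j(X)$ when $X$ has diameter at most $L^{N-1}$.
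\end{theorem}

By (i), $K_j$ stays in its ball for as long as $V_j\in\D_j$. We say in that case that
the flow \emph{is in the domain}.

\subsection{The tricritical flow}

\begin{theorem}[{\cite[Sections~2.3--2.4, 4.2, 5.1]{BLS}}]\label{thm:flow}
There is a continuous function $A_m=1+O(a)$, with $A_0=A$, such that the flow
started from \eqref{init} at $(g^*(m^2),\nu^*(m^2))$ exists at all scales, with
$L^j|g_j|,L^{2j}|\nu_j|,|z_j|=O(a_j)$. For $m>0$ we have $\chi=A_m/m^2$, and
$e^{u_N|\Lambda|}Z_N^\varnothing\to1$ in the $T_0(\ell_N)$-seminorm. For $m=0$ we
have $\lambda_{v,j}=1+O(\ta_{j\wedge j_x})$ and $G_x^c=Aq_\infty$.
\end{theorem}

We call this the \emph{reference flow}, and mark it with a star. We take $C_\D$ large
enough that, for $j\le j_m$, it stays at distance at least $c\ta_j$ from the boundary
of $\D_j$.

In \cite[Proposition~3.5 and Section~4.1]{BLS}, a change of variables
$\mu=(L^{2j}\nu_j,L^jg_j,a_j,z_j)+O(\ta_j^2)$ puts the bulk flow of
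$\mu=(\mu_1,\mu_2,\mu_3,\mu_\Delta)$ in triangular form. The correction is a
quadratic polynomial which vanishes for $j=0$. We also diagonalise the linear part,
by Wick ordering. With $c_j=L^jC_{>j;0,0}$, let $\xi_3=\mu_3$,
$\xi_\Delta=\mu_\Delta$, and
\[
 \xi_2=\mu_2+\tfrac32(n+4)c_j\mu_3,\qquad
 \xi_1=\mu_1+(n+2)c_j\mu_2+\tfrac34(n+2)(n+4)c_j^2\mu_3 .
\]
The flow becomes
\begin{equation}\label{flow}
\begin{aligned}
 \xi_{3,+}&=\xi_3-\beta_j\xi_3^2+e_3,&
 \xi_{2,+}&=L\xi_2(1-p_2\beta_j\xi_3)+\beta_j''\xi_3^2+e_2,\\
 \xi_{\Delta,+}&=\xi_\Delta+\beta_j'\xi_3^2+e_\Delta,&
 \xi_{1,+}&=L^2\xi_1+Q_j(\xi_2,\xi_3)+e_1 .
\end{aligned}
\end{equation}
Here $Q_j$ is a quadratic form, all coefficients are bounded, and the $e_i$ obey the
same bounds as $R$. We need the value
\begin{equation}\label{betaprime}
 \beta_j'=\tfrac94(n+2)(n+4)\big(w_{j+1}^{(5,**)}-w_j^{(5,**)}\big).
\end{equation}
To see it, recall from \cite[Section~3.5]{BLS} that $-\beta_j'a_j^2$ is the increment
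of the coefficient of $\frac12\varphi\cdot(-\Delta\varphi)$ in the localised
second-order term generated by $a_j\tau^3$. Only the term with five contractions
contributes. It equals
$\frac94(n+2)(n+4)a_j^2\sum_yw_{j;x,y}^5\varphi_x\cdot\varphi_y$, and Taylor expansion
of $\varphi_y$ gives \eqref{betaprime}.

\begin{lemma}\label{lem:asy}
For the reference flow with $m=0$, $\xi_{1,j}$ and $\xi_{2,j}$ are $O(\ta_j^2)$, and
\[
 a_j\sim\frac{16\pi^2}{{\sf b}\,j\log L},\qquad z_j\sim-\frac{{\sf c}_n}{j\log L}.
\]
\end{lemma}

\begin{proof}
The first claim follows by solving \eqref{flow} backwards. We have
$C_{0,x}=(4\pi|x|)^{-1}+O(|x|^{-3})$ and $w_j=C+O(L^{-j})$, and $w_j$ has range
$\frac12L^j$. Hence
\[
 w_j^{(3)}=\frac{j\log L}{16\pi^2}+O(1),\qquad
 w_j^{(5,**)}=\frac{j\log L}{3(16\pi^2)^2}+O(1).
\]
Since $\xi_{3,j+1}^{-1}=\xi_{3,j}^{-1}+\beta_j+O(\ta_j)$, the formula for $a_j$
follows. Since $z_j\to0$, we have
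$z_j=-\sum_{l\ge j}\beta_l'\xi_{3,l}^2+O(\ta_j^2)$. Summation by parts gives
$z_j\sim-3(n+2)(n+4)/(4{\sf b}^2j\log L)$, as claimed.
\end{proof}

\subsection{Estimates at a fixed scale}

For a $k$-block $B$, let $B^+$ be the concentric cube of side $19L^k$. With $p$ a large
fixed integer, and with a sum over all $\nabla^i$ understood, let
\[
 \omega_B(\varphi)^2=\sum_{i=0}^pL^{k(1+2i)}|B^+|^{-1}\sum_{x\in B^+}|\nabla^i\varphi_x|^2 .
\]
Let $\tilde\omega_B^2$ be the part with $i\ge2$. By the lattice Sobolev inequality, the
test-function norm of $\varphi$ on $X^\Box$ is $O(\max_{B\subset X}\omega_B)$. The
regulator $\tilde G_k$ ignores affine functions, so similarly
$\tilde G_k(X)\le\prod_{B\subset X}e^{\epsilon_0\tilde\omega_B^2}$, where
$\epsilon_0=O(\ell_0^{-2})$ is as small as we wish. Let
$\G(X)=\prod_{B\subset X}(1+\omega_B)^{24}e^{\epsilon_0\tilde\omega_B^2}$.

\begin{lemma}\label{lem:pt}
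If $(V,K)$ is in the domain at scale $k$, $X$ is connected, and $b\in[0,1]$, then
\begin{gather*}
 \|V(B)\|_\varphi\le O(\ta_k)(1+\omega_B)^6,\qquad
 \|W(B)\|_\varphi\le O(\ta_k^2)(1+\omega_B)^{10},\\
 \|e^{-bV(B)}\|_\varphi,\ \|I(B)\|_\varphi\le O(1)e^{\epsilon_0\tilde\omega_B^2},\qquad
 \|K(X)\|_\varphi\le O(\ta_k^{3+\alpha_X})\G(X).
\end{gather*}
\end{lemma}

\begin{proof}
The first line is the polynomial estimate \cite[Proposition~3.10]{BS1}. The bounds on
$e^{-bV}$ and $I$ are the stability estimates \cite[Proposition~B.1]{BLS} and
\cite[Proposition~2.2]{BS4}. For $K$ we use the change-of-norm estimate
\cite[Proposition~3.11]{BS1},
\[
 \|F\|_\varphi\le O(1)(1+\max_B\omega_B)^{15}
 \Big(\|F\|_0+(\ell_k/h_k)^{15}\sup_{b\in[0,1]}\|F\|_{T_{b\varphi}(h_k)}\Big),
\]
together with \eqref{Wnorm} and $(\ell_k/h_k)^{15}\ta_k^{1/2}\asymp\ta_k^3$.
\end{proof}

For a Gaussian field of covariance $\Gamma$ and a form $Q\ge0$, we have
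$\E e^{(\psi,Q\psi)}\le e^{2\operatorname{Tr}Q\Gamma}$ if
$\|Q^{1/2}\Gamma Q^{1/2}\|\le\frac14$. For $\Gamma=C_l$ with $l>k$, \eqref{Cbd} and the
finite range give the following bounds on this trace and norm, up to a constant and
a factor $L^{-40(l-j_m)_+}$:
\begin{equation}\label{trace}
 \sum_{B\subset X}\omega_B^2:\quad|X|L^{-(l-k)},\ \ L^{2(l-k)};\qquad\quad
 \sum_{B\subset X}\tilde\omega_B^2:\quad|X|L^{-5(l-k)},\ \ L^{-2(l-k)} .
\end{equation}
Since $\hat C_l(p)\le O_i(L^{2l})(1+L^l|p|)^{-i}$ for every $i$, the same bounds hold
for the nonzero torus modes of $C_l$ when $l\ge N$. Thus, if $\Gamma$ is any sum of
these covariances over $l>k$, and $\ell_0$ is large, then
\begin{equation}\label{gauss}
 \E_\Gamma\prod_{B\subset X}e^{2\epsilon_0\tilde\omega_B^2}\le2^{|X|}.
\end{equation}
We say that a random field $\psi$ is \emph{dominated} by $\Gamma$ if
$\E e^{(f,\psi)}\le e^{2(f,\Gamma f)}$ for all $f$. Then each
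$L^{k(1/2+i)}\nabla^i\psi_x$ is uniformly sub-Gaussian. By convexity,
\begin{equation}\label{tail}
 \E e^{c\,\omega_B(\psi)^2}\le2,\qquad\text{with $c>0$ independent of $\ell_0$.}
\end{equation}

\section{Perturbation of the RG flow}

We now vary $(g_0,\nu_0)$, with $m,a_0,z_0$ fixed at their reference values. Only
the bulk is considered in this section.

\begin{prop}\label{prop:chart}
There is $\eta>0$ such that, for finite $k\le j_m$, the map
$(g_0,\nu_0)\mapsto(\xi_{1,k},\xi_{2,k})$ is a biholomorphism from a neighbourhood
$\U_k$ of $(g_0^*,\nu_0^*)$ onto the polydisc $|\xi_i-\xi^*_{i,k}|<\eta\ta_k$
($i=1,2$). On $\U_k$ and for $j\le k$, $V_j$ is in $\D_j$ at distance at least $c\ta_j$
from the boundary, and
\begin{equation}\label{diff}
 d\xi_{1,j}=L^{2j}\rho_j(d\nu_0+\kappa_j\,dg_0),\qquad
 d\xi_{2,j}=L^j\pi_j\,dg_0+O(\ta_j^2)\,d\xi_{1,j}.
\end{equation}
The differentials of $\xi_{3,j},\xi_{\Delta,j},K_j$ are
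$O(\ta_j^2)(|d\xi_{1,j}|+|d\xi_{2,j}|)$. Also $\rho_0=\pi_0=1$, $\kappa_0=(n+2)c_0$, and
\begin{equation}\label{rec}
 \frac{\rho_{j+1}}{\rho_j}=1+O(\ta_j^2),\quad
 \frac{\pi_{j+1}}{\pi_j}=\Big(\frac{\xi_{3,j+1}}{\xi_{3,j}}\Big)^{p_2}(1+O(\ta_j^2)),\quad
 \kappa_{j+1}-\kappa_j=O(\ta_jL^{-j}|\pi_j|).
\end{equation}
\end{prop}

\begin{proof}
We first prove the differential estimates for any flow which is in the domain up to
scale $j$. Let ${\sf X}_j=\partial_{\nu_0}(\xi_j,K_j)$, and define $L^{2j}\rho_j$ to be
its $\xi_1$ component. Suppose that its $K$ component is at most
$B'\ta_j^2L^{2j}|\rho_j|$, and its other components at most $B\ta_j^2L^{2j}|\rho_j|$.
By \eqref{flow} and Theorem~\ref{thm:step}(i), one step multiplies the $\xi_1$ component
by $L^2(1+O(\ta_j^2))$. It replaces $B'$ by $L^{-2}(\frac14B'+O(1))$ and $B$ by
$L^{-2}(2LB+O(1+B'))$, up to factors $1+O(a)$. The induction closes if $B'$ and then $B$
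are large.

Next, choose $\kappa_j$ so that
${\sf Y}_j=\partial_{g_0}(\xi_j,K_j)-\kappa_j{\sf X}_j$ has no $\xi_1$ component, and
define $L^j\pi_j$ to be its $\xi_2$ component. Suppose that its other components are
$O(\ta_j^2L^j|\pi_j|)$. One step multiplies the $\xi_2$ component by
$L(1-p_2\beta_j\xi_3+O(\ta_j^2))$. It preserves the bound on the $\xi_3,\xi_\Delta,K$
components as before, now with one factor $L$ to spare. It also creates a $\xi_1$
component $O(\ta_jL^j|\pi_j|)$. To remove this, we subtract
$(\kappa_{j+1}-\kappa_j){\sf X}_{j+1}$, which changes the other components only by
$O(\ta_j^3L^j|\pi_j|)$. This proves \eqref{diff}--\eqref{rec}. In particular,
$\rho_j=1+O(a)$ and $|\pi_j|\asymp(\ta_j/a)^{p_2}$.

By \eqref{diff}, the map to $(\xi_{1,k},\xi_{2,k})$ is locally invertible. A unit
variation of $(\xi_{1,k},\xi_{2,k})$ corresponds to $dg_0=O(L^{-k}/|\pi_k|)$ and
$d\nu_0+\kappa_kdg_0=O(L^{-2k})$. By \eqref{diff}--\eqref{rec}, it changes $\xi_j$ by
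$O(2^{-(k-j)})$. We lift each radius of the polydisc, starting from the reference point.
While the lift exists, $|\xi_j-\xi_j^*|\le O(\eta\ta_j)$ for all $j\le k$. For small
$\eta$ the flow therefore stays away from the boundary of the domain, and the lift
exists along the whole radius. It solves a holomorphic ODE, so it defines a holomorphic
inverse.
\end{proof}

Let $\frac12\U_k$ be the image of the polydisc of half the radius. The bound
$O(2^{-(k-j)})$ and analytic continuation give a constant $s_1$ such that
\begin{equation}\label{nest}
 \U_k\subset\tfrac12\U_j\qquad(j\le k-s_1).
\end{equation}
As $k\to\infty$ and $m\to0$, the set $\U_k$ shrinks to the tricritical initial
condition. For fixed $j$, the quantities $\rho_j,\kappa_j,\pi_j$ are continuous in the
mass and initial condition, and the errors in \eqref{rec} are uniformly summable. Hence
there are real constants $\rho,\kappa$ and $\pi_*>0$ such that, uniformly on $\U_k$,
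\begin{equation}\label{limits}
 \rho_k\to\rho=1+O(a),\qquad A_m\kappa_k\to\kappa=(n+2)C_{0,0}+O(a),\qquad
 \pi_k\,\xi_{3,k}^{-p_2}\to\pi_* .
\end{equation}
From now on we also regard $\U_k$ as a set of points $(g,\nu)$, via \eqref{init}.

\section{Proof of Theorem~\ref{thm:G}(ii)}

We use the reference flow with $m=0$. Fix $s\ge1$, and let $J=j_x+s$, $N=J+1$ and
$k=j_x-k_0$, where $k_0$ is a large constant. We evaluate
$\Gamma_J=(\log Z_J(0))^{\xx\yy}$ twice, from scale $J$ and from scale $k$.

\smallskip\noindent\emph{Scale $J$.}
There are only $L^3$ blocks, $V_J$ vanishes at $\varphi=0$, and $W_J^{\xx\yy}=0$. Thus
\eqref{IK} gives $\Gamma_J=q_J+O(\ta_J^3\ell_{\sigma,J}^{-2})$. We sum the increments of
$q$ beyond scale $J$, using Theorems~\ref{thm:step}--\ref{thm:flow} and
$C_{>J}=O(L^{-J})$, and obtain
\begin{equation}\label{qinf}
 q_\infty=\Gamma_J+C_{>J;\xx,\yy}+O(4^{-s}\ta_k|x|^{-1}).
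\end{equation}

\noindent\emph{Scale $k$.}
There are $O_s(1)$ blocks, so we can multiply out $F=(I_k\circ K_k)(\Lambda)$. In norm,
$V,W,K$ have orders $\ta_k,\ta_k^2,\ta_k^3$, and extraction of each $\sigma$ costs
$\ell_k/\ta_k$. If $K^{\xx\yy}(X)\ne0$ then $X^\Box$ contains both points, so
$\alpha_X\ge1$ when $k_0$ is large. Such terms therefore have order $\ta_k^4$. With
$V=V_k^\varnothing(\Lambda)$ and $\varphi_v$ short for $e\cdot\varphi_v$, we find
\begin{equation}\label{Fexp}
\begin{aligned}
 F^\varnothing&=1-V+O_s(\ta_k^2),\\
 F^\xx&=\lambda_\xx\varphi_\xx(1-V)+W^\xx+O_s(\ta_k^2\ell_k),\\
 F^{\xx\yy}&=\lambda_\xx\lambda_\yy\varphi_\xx\varphi_\yy(1-V)
 +\lambda_\xx\varphi_\xx W^\yy+\lambda_\yy\varphi_\yy W^\xx+O_s(\ta_k^2\ell_k^2).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:pt}, the errors are bounded in norm by the indicated multiples of
$\G(\Lambda)$.

Gaussian integration by parts gives the exact identity
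$F^\xx=(\varphi_\xx+(w_k\partial)_\xx)F^\varnothing$. We differentiate it at $\varphi=0$
in the constant direction $e$. By translation invariance, the right-hand side gives
$1-\nu_kw_k^{(1)}+O_s(\ta_k^2)$. By \eqref{Wx}, the left-hand side gives
$\lambda_\xx+c_\xx-\lambda_\xx\nu_kw_k^{(1)}+O_s(\ta_k^2)$. Since
$\lambda_\xx=1+O(\ta_k)$ and $\nu_kw_k^{(1)}=O(\ta_k)$, it follows that
$\lambda_\xx+c_\xx=1+O_s(\ta_k^2)$. The same holds at $\yy$. Therefore
\[
 F^{\xx\yy}=\varphi_\xx\varphi_\yy(1-V)-\varphi_\xx(w_k\partial)_\yy V
 -\varphi_\yy(w_k\partial)_\xx V+O_s(\ta_k^2\ell_k^2).
\]

We integrate with covariance $\Gamma=w_J-w_k$. The errors are integrable by
\eqref{gauss} and the Cauchy--Schwarz inequality. For $n=0$ we also use that the
Grassmann integration is a contraction \cite[Proposition~3.19]{BS1}. The means of
$F^\xx$ and $F^\yy$ vanish by symmetry, and $q_k=0$. The mean Hessian of $V$ is
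$\Sigma=\nu'-z_k\Delta$, where $\nu'=\nu_J+O_s(\ta_k^2L^{-2k})$ is the first-order
evolution of $\nu_k$. By integration by parts,
\[
 \Gamma_J=(\Gamma-\Gamma\Sigma\Gamma-\Gamma\Sigma w_k-w_k\Sigma\Gamma)_{\xx,\yy}
 +O_s(\ta_k^2|x|^{-1}).
\]
Both $w_k$ and $w_k\Sigma w_k$ vanish at $(\xx,\yy)$, so the main term is
$(w_J-w_J\Sigma w_J)_{\xx,\yy}$. By \eqref{Cbd}, $w_J*w_J=O(L^J)$ and
\[
 w_J(-\Delta)w_J=w_J+(\Delta C_{>J})*w_J=C+O(L^{-J}).
\]
Since $\nu_J=O(\ta_JL^{-2J})$, \eqref{qinf} now gives
\[
 q_\infty=(1-z_k)C_{\xx,\yy}+\big(O(4^{-s}\ta_k)+O_s(\ta_k^2)\big)|x|^{-1}.
\]
We let $|x|\to\infty$ and then $s\to\infty$. Since $k\log L\sim\log|x|$, the result
follows from Lemma~\ref{lem:asy}. \qed

\section{The disordered phase}

\subsection{Integration beyond the mass scale}

Let $Z_N(y)$ denote $Z_N$ at the constant field $ye$. For $n=0$, this means
$\phi=\bar\phi=y/\sqrt2$ with the Grassmann fields set to zero.

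\begin{prop}\label{prop:cluster}
Fix $s\ge1$. Let $m>0$ be small depending on $s$, and let $k=j_m-s$. On $\U_k$ and for
$|y|\le\ell_k$, the function $f_N(y)=-u_k-|\Lambda|^{-1}\log Z_N^\varnothing(y)$ and its
first four derivatives converge uniformly as $N\to\infty$. The limit is holomorphic on
$\U_k$. With $\E$ the expectation over the field $ye+\zeta$, where $\zeta$ has covariance
$C_{>k}$,
\begin{equation}\label{fexp}
 f(y)=\E V_{k,0}-L^{-3k}\E W_k(B)-\tfrac12\sum_x\E(V_{k,0};V_{k,x})+O_s(\ta_k^3L^{-3k}).
\end{equation}
Each $y$-derivative of the error costs a factor $L^{k/2}$. If the flow with observables
is in the domain at scale $k$, then $(\log Z_N(0))^{\xx\yy}$ converges, and its limit is
$q_k+O_s(\ell_{\sigma,k}^{-2})$.
\end{prop}

\begin{proof}
\emph{Step 1: interpolation.}
For complex $b$, let
\[
 I_b(B)=1-bV(B)+b^2\big(\tfrac12V(B)^2+W(B)\big)+b^3E(B),
\]
with $E$ defined by $I_1=I$. Let $K_b=b^3K$ on connected polymers. Then
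$(I_b\circ K_b)(\Lambda)=\sum_X{\sf H}(X)$, where ${\sf H}=(I_b-1)\circ K_b$ factorises over
connected components. By Lemma~\ref{lem:pt} and Taylor's formula,
$\|E(B)\|_\varphi\le O(\ta_k^3)\G(B)$. Let $\epsilon$ be small depending on $s$, and let
$\ta_k^\alpha\le\epsilon$. For $|b|\le\epsilon/\ta_k$ and connected $Y$, we obtain
\[
 \|{\sf H}(Y)\|_\varphi\le O(\epsilon^{1/3})^{|Y|}\G(Y).
\]

\noindent\emph{Step 2: telescoping.}
Let $\zeta_l$ ($k<l\le N$) be independent fields with covariances $C_l$, the last being
$C_{N,N}$. Let ${\sf H}_{k+1}(Y)={\sf H}(Y,ye+\zeta_{k+1})$, and for $l>k+1$ let
\[
 {\sf H}_l(Y)={\sf H}\Big(Y,ye+\sum_{i\le l}\zeta_i\Big)-{\sf H}\Big(Y,ye+\sum_{i<l}\zeta_i\Big).
\]
We keep Taylor expansions to fourth order in $y$ and to first order in each $\sigma$.
With the weights $\ell_k$ and $\ell_{\sigma,k}$, these form a commutative Banach algebra.
Set $\delta_l=L^{-(l-k)/2-10(l-j_m)_+}$ and
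\[
 Q_B=\sum_l\big(\epsilon_02^{l-k}\tilde\omega_B(\zeta_l)^2
 +\theta\delta_l^{-2}\omega_B(\zeta_l)^2\big).
\]
By \eqref{trace}, $\E\exp\sum_{B\subset X}Q_B\le2^{|X|}$ if $\theta=\theta(s)$ is small.
The smallness required of $\epsilon_0$ is independent of $s$.

By the mean value theorem, ${\sf H}_l(Y)$ is bounded by the norm of ${\sf H}(Y)$ at an
intermediate field, times $O(\max_{B\subset Y}\omega_B(\zeta_l))$. By the Cauchy--Schwarz
inequality, the first sum in $Q_B$ dominates the exponent in $\G(B)$. The second sum
dominates $\omega_B(\zeta_l)/\delta_l$ and the polynomial in $\G(B)$, at the cost of a
factor $O_s(1)$. Therefore
\begin{equation}\label{mol}
 \|{\sf H}_l(Y)\|\le\delta_l\,O_s(\epsilon^{1/3})^{|Y|}\exp\sum_{B\subset Y}Q_B .
\end{equation}

For $n=0$, we give the Grassmann part of $\zeta_l$ the weight $\frac14\delta_l\ell_k$ in the
norm. These weights sum to at most $\frac14\ell_k$, so substitution of the sum of the fields
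does not increase the norm \cite[Proposition~3.12]{BS1}. This remains true if the Grassmann
part of $\zeta_l$ is multiplied by a complex number of modulus at most $\delta_l^{-1}$. The
Schwarz lemma then supplies the factor $\delta_l$ for the Grassmann part of the difference,
and \eqref{mol} holds. By \eqref{Cbd}, $C_l$ has test-function norm at most $1$ for its
weight when $\ell_0$ is large. Hence the Grassmann integration is a contraction
\cite[Proposition~3.19]{BS1}.

\smallskip\noindent\emph{Step 3: cluster expansion.}
Call two pairs $(Y,l)$ and $(Y',l')$ \emph{adjacent} if
${\rm dist}(Y^\Box,Y'^\Box)\le L^{l\wedge l'}$. By the finite-range property, the expectation
factorises over families with no adjacency between them. Thus $\E\sum_X{\sf H}(X)$ is the
partition function of a hard-core gas. Its particles are the adjacency-connected families $S$
of pairs whose polymers do not touch, and their activities obey
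\[
 \Big\|\E\prod_{(Y,l)\in S}{\sf H}_l(Y)\Big\|\le\prod_{(Y,l)\in S}\delta_l\,O_s(\epsilon^{1/3})^{|Y|}.
\]
At most $|Y|\,O(1)^iL^{3(l'-k)}$ pairs $(Y',l')$ with $|Y'|=i$ are adjacent to $(Y,l)$. Also,
$\sum_l\delta_lL^{4(l-k)}=O_s(1)$. Summation over spanning trees of $S$ therefore verifies the
Koteck\'y--Preiss condition \cite{KP86}, with size function $\sum_{(Y,l)\in S}|Y|$, when
$\epsilon$ is small. The condition holds even with an extra factor $L^{l-k}e^{|Y|}$ for each pair.

The logarithm is thus a sum over clusters, and the sum of norms over the clusters which meet a
given block is $O(1)$. Because of the extra factors, clusters which involve $l=N$ or have
diameter at least $\frac12L^{N-1}$ contribute $O(L^{-(N-k)})$ per block. The other clusters are
independent of $N$, by Theorem~\ref{thm:step}(iii). This proves convergence and holomorphy.

The logarithm per block is bounded and holomorphic for $|b|\le\epsilon/\ta_k$. Its value at $b=1$
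is therefore its second-order Taylor polynomial plus $O_s(\ta_k^3)$, which is \eqref{fexp}.
Finally, only clusters which come near $\xx$ contribute to the coefficient of
$\sigma_\xx\sigma_\yy$. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chi}}\label{sec:pfchi}

Let $\Pi_N(h)=|\Lambda|^{-1}\log\langle e^{h\sum_xe\cdot\varphi_x}\rangle$. For $n=0$, read
$(\phi+\bar\phi)/\sqrt2$ for $e\cdot\varphi$. Then $\chi_N=\Pi_N''(0)$, and we define
$\chi_4=\lim_N\Pi_N''''(0)$. These are functions of $(g,\nu)$ which do not depend on the
choice of $m$. Completion of the square gives
\[
 \Pi_N(h)=\frac{A_mh^2}{2m^2}-f_N(A_m^{1/2}m^{-2}h)+f_N(0).
\]
By Proposition~\ref{prop:cluster}, $\chi$ and $\chi_4$ exist and are holomorphic on $\U_k$. For
$n\ge1$ the pressure is even and $C^2$ near $h=0$, so $M(g,\nu,0)=0$ at the real points of $\U_k$.
The first term of \eqref{fexp} gives
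\[
 A_m\chi^{-1}=m^2+L^{-2k}(\xi_{1,k}+O_s(\ta_k^2)),\qquad
 \chi_4=-A_m^2m^{-8}L^{-k}(6\xi_{2,k}+O_s(\ta_k^2)).
\]
We drop the index $k$ from $\xi$. By the Cauchy estimates, on $\frac12\U_k$,
\begin{equation}\label{dchi}
\begin{aligned}
 A_mL^{2k}\,d\chi^{-1}&=(1+O_s(\ta_k))\,d\xi_1+O_s(\ta_k)\,d\xi_2,\\
 -A_m^{-2}m^8L^k\,d\chi_4&=O_s(\ta_k)\,d\xi_1+(6+O_s(\ta_k))\,d\xi_2 .
\end{aligned}
\end{equation}
Let $\mathcal O_s$ be the union, over small $m$, of the real parts of $\frac12\U_{j_m-s}$. It is
open, and at each of its points $m^2\asymp\chi^{-1}$. By \eqref{diff} and \eqref{limits}, as
$\chi\to\infty$ in $\mathcal O_s$,
\begin{equation}\label{grad}
 \partial_\nu\chi^{-1}\to\rho,\qquad\partial_g\chi^{-1}\to\rho\kappa .
\end{equation}
The main task is to show that $\mathcal O_s$ contains the cones in the theorem.

\smallskip\noindent\emph{Position of the reference curve.}
On the reference curve, Theorem~\ref{thm:flow} gives
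$\Pi_N''''(0)=O_m(|\Lambda|^{-1}\ell_N^{-4})\to0$. Thus the curve lies in the set $\{\chi_4=0\}$.
By \eqref{dchi} with $s=1$, this set is a one-dimensional manifold in $\mathcal O_1$, along which
$d\xi_2=O(\ta_k)d\xi_1$. The function $\chi^{-1}$ is a local coordinate on it, and is therefore
monotone on each component. By \eqref{diff},
\[
 |dg/d\chi^{-1}|\le O(L^k\ta_k/\pi_k)=O\big(m^{-1}(\log m^{-1})^{p_2-1}\big).
\]
The curve is connected, and it tends to $(g_c,\nu_c)$ with $\chi^{-1}\to0$. Integration gives
\[
 |g^*(m^2)-g_c|\le C_1D_m,\qquad D_m=m(\log m^{-1})^{p_2-1}.
\]

\noindent\emph{Level curves.}
By \eqref{dchi}, $d\xi_1=O_s(\ta_k)d\xi_2$ on the level set of $\chi$ through
$(g^*(m^2),\nu^*(m^2))$. This set therefore extends in $\frac12\U_k$ over the interval
$|\xi_2-\xi_2^*|\le\frac14\eta\ta_k$. By \eqref{diff}, it is a graph $\nu=\Psi(m,g)$ over an interval
containing $|g-g^*(m^2)|\le cL^sD_m$, with $c$ independent of $s$. We fix $s=s_0$ so that
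$cL^{s_0}\ge C_1+1$. Then $\Psi(m,g)$ is defined for $|g-g_c|\le D_m$. It solves the ODE
$d\nu/dg=-\partial_g\chi/\partial_\nu\chi$ in $\mathcal O_{s_0}$, with an initial point that is
continuous in $m$. Hence $\Psi$ is continuous in $m$. Its slope is $-\kappa+o(1)$, by \eqref{grad}.

\smallskip\noindent\emph{Susceptibility.}
The range of $m\mapsto\Psi(m,g_c)$ is an interval. On it, $\chi^{-1}(g_c,\cdot)$ is positive and, by
\eqref{grad}, increasing. As $m\downarrow0$, $\Psi(m,g_c)\to\nu_c$ and $\chi^{-1}=m^2/A_m\to0$. Thus
$\nu_c$ is the left endpoint of the interval, and $\Psi(m,g_c)-\nu_c\sim m^2/(A\rho)$. It follows that
\[
 \Psi(m,g)=\nu_c-\kappa(g-g_c)+\frac{m^2}{A\rho}+o(m^2)\qquad\text{if $g-g_c=O(m^2)$}.
\]
By the intermediate value theorem, every $(g,\nu)$ with $|g-g_c|\le{\sf K}t$ and $t$ small obeys
$\nu=\Psi(m,g)$ for some $m$ with $m^2\sim A\rho t$. Therefore $\chi=A_m/m^2\sim1/(\rho t)$.

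\smallskip\noindent\emph{Two-point function.}
Fix $x$. As $t\downarrow0$, the flow with observables converges to the massless reference flow at each
fixed scale. Since $\lambda$ is constant from scale $j_x$ on, the flow remains in the domain up to
scale $k$. The increments of $q$ are $O(L^{-j}+\ell_{\sigma,j}^{-2})$, which is summable. By
Proposition~\ref{prop:cluster} and dominated convergence,
$G_x=A_m(q_k+O(\ell_{\sigma,k}^{-2}))\to Aq_\infty=G_x^c$.

\smallskip\noindent\emph{Specific heat.}
By \eqref{nest}, our point lies in $\frac12\U_k$ with $k=j_m-s$, for every fixed $s\ge s_0+s_1$. There,
$c_H=-A_m^2\partial_{\nu_0}^2(u_k+f(0))$. By \eqref{diff}, the flow up to scale $j\le k$ is in the domain
on a $\nu_0$-disc of radius $c\ta_jL^{-2j}$. The Cauchy estimates and \eqref{rec} give
$\partial_{\nu_0}\rho_j=O(\ta_jL^{2j})$, and hence $\partial_{\nu_0}^2\xi_j=O(\ta_jL^{4j})$. Any holomorphic
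quantity which is a bounded linear function of $\xi_j$ plus $O(\ta_j^2)$ therefore has second derivative
$O(L^{4j})$.

This applies to the rescaled couplings, to $L^{3j}(u_{j+1}-u_j)$, and to $L^{3k}$ times the first two terms of
\eqref{fexp}. So $u_k$ and these two terms contribute $O(L^k)$, uniformly in $s$. The error in \eqref{fexp}
contributes $O_s(\ta_kL^k)$. The third term is a quadratic form in the rescaled couplings, whose
$\nu_0$-derivative is $L^{2k}\rho_k$ in the $\tau$ direction, plus $O(\ta_kL^{2k})$. Consequently
\[
 A_m^{-2}c_H=\frac n2\rho_k^2\sum_xC_{>k;0,x}^2+O(L^k)+O_s(\ta_kL^k).
\]
The sum is $\sum_xC_{0,x}^2+O(L^k)$, and $\sum_xC_{0,x}^2\sim(8\pi m)^{-1}$. Since $L^k\le L^{-s}/m$, we can let
$t\downarrow0$ and then $s\to\infty$. This gives $c_H\sim nA^2\rho^2/(16\pi m)$ with $m^2\sim A\rho t$. \qed

\section{The equation of state}\label{sec:eos}

In this section $n\ge1$, $m=0$, all couplings are real, and there are no observables. Until
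Section~\ref{sec:pfM}, $M$ and $h$ refer to the rescaled field of \eqref{init}. We assume that the flow is in
the domain up to scale $k$, and write
\[
 \ta=\ta_k,\qquad{\sf n}=|\Lambda|L^{-3k},\qquad\hat y=L^{k/2}y,\qquad\hat h=L^{5k/2}h .
\]
We also assume that $0\le\hat h\le\ta$. The Landau polynomial at scale $k$ is
\[
 \Phi_k(\hat y)=\tfrac18\xi_3|\hat y|^6+\tfrac14\xi_2|\hat y|^4+\tfrac12\xi_1|\hat y|^2-\hat h\,e\cdot\hat y
 \qquad(\hat y\in\R^n).
\]

\subsection{The long-wavelength field}

Let $P_\Gamma$ be the Gaussian measure whose covariance $\Gamma$ has Fourier multiplier
$1_{p\ne0}\hat C_{>k}(p)$ on the torus. We write $\varphi=y+\psi+\zeta$, where $y\in\R^n$ has Lebesgue measure,
$\psi$ has law $P_\Gamma$, and $\zeta$ has covariance $w_k$. Give the triple the weight
$Z_0(\varphi)e^{|\Lambda|he\cdot y}$, and let $\PP$ be the resulting probability measure. Its normalisation is
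\[
 \mathcal Z=\int dy\,e^{|\Lambda|he\cdot y}\,\E_\Gamma Z_k(y+\psi).
\]
A shift of $y$ by the average of $\zeta$ shows that $\varphi$ has the Gibbs distribution. It also shows that
$\mathcal Z$ is the partition function times $e^{\frac12h^2w_k^{(1)}|\Lambda|}$, times a factor which depends only
on $N$ and $A$.

Conditionally on $\varphi$, the variable $y$ is Gaussian, with mean $\bar\varphi+hw_k^{(1)}e$ and variance
$w_k^{(1)}/|\Lambda|$. Here $\bar\varphi$ is the spatial average. Also, $\psi$ is conditionally Gaussian, with mean
$\Gamma(-\Delta)\varphi$ and covariance at most $\Gamma$. Since $L$ is even, Gaussian domination \cite{FSS} gives
\[
 \langle e^{(-\Delta f,\varphi)}\rangle\le e^{(f,-\Delta f)/(2A)}
\]
for all $f$ and $h$. As $\Gamma(-\Delta)\le1$, it follows that \emph{$\psi$ is dominated by $\Gamma$ under $\PP$}.

Below, $\Ent$ denotes relative entropy, and constants may depend on a number $T$ which is fixed before $a$.

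\begin{lemma}\label{lem:transport}
Suppose that $\psi$ has a law $\mathbb Q$ which is dominated by $\Gamma$, and that
$\Ent(\mathbb Q|P_\Gamma)=O(\ta{\sf n})$. Then, for $|\hat y|\le T+1$ and large $N$,
\[
 \E_{\mathbb Q}V_k(\Lambda,y+\psi)-|\Lambda|he\cdot y={\sf n}\big(v_k+\Phi_k(\hat y)+O(\ta^{7/6})\big),
\]
where $v_k=O(\ta)$ does not depend on $y$ or $\mathbb Q$.
\end{lemma}

\begin{proof}
For $\mathbb Q=P_\Gamma$ this follows from the definition of $\xi$, since $\Gamma_{0,0}\to C_{>k;0,0}$. In general,
Talagrand's inequality \cite{Tal} couples $\psi$ to a field $\psi'$ with law $P_\Gamma$, so that
$\delta\psi=\psi-\psi'$ obeys
\[
 \E(\delta\psi,-\Delta\,\delta\psi)\le\E(\delta\psi,\Gamma^{-1}\delta\psi)\le2\Ent(\mathbb Q|P_\Gamma)=O(\ta{\sf n}).
\]
Thus the modes $|p|>\theta L^{-k}$ contribute $O(\theta^{-2}\ta)$ to $L^k|\Lambda|^{-1}\E\|\delta\psi\|_2^2$. By
domination, the modes $0<|p|\le\theta L^{-k}$ contribute $O(\theta)$. With $\theta=\ta^{1/3}$, the mean square of
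$L^{k/2}\delta\psi$ is $O(\ta^{1/3})$. By \eqref{tail} and the Cauchy--Schwarz inequality, replacing $\psi$ by $\psi'$
changes the mean of the on-site part of $V_k(\Lambda)$ by $O(\ta^{7/6}{\sf n})$. It changes the mean of the $z_k$ term
by $O(\ta^{3/2}{\sf n})$.
\end{proof}

\subsection{Free energy bounds}

Let $R^2=C_2\log\ta^{-1}$, with $C_2$ chosen so that \eqref{tail} gives probability $O(\ta^{20})$ to the event
$\omega_B(\psi)>R/2$. Call a block \emph{bad} if $\omega_B(\varphi)>R$. Since $C_2$ is independent of $\ell_0$, we may
assume that $\G(B)\le O(\ta^{-\alpha/10})$ on good blocks.

\begin{lemma}\label{lem:logZ}
Let $\mathcal E_B=C\ta^2(1+\omega_B)^{10}+C(1+\omega_B)^61_{B\,{\rm bad}}$, with $C$ large. For every field,
\[
 \log Z_k+u_k|\Lambda|+V_k(\Lambda)\le\sum_B\mathcal E_B .
\]
If no block is bad, then the left-hand side is also at least $-\sum_B\mathcal E_B$.
\end{lemma}

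\begin{proof}
We have $|I(B)|\le\bar I(B)=e^{-V(B)+|W(B)|}$. By Lemma~\ref{lem:pt}, $\G(B)/\bar I(B)$ is $O(\ta^{-\alpha/10})$ on good
blocks, and is at most $e^{C(1+\omega_B)^6}$ on bad ones. The numbers
$k_Y=O(\ta^{3+\alpha_Y})O(\ta^{-\alpha/10})^{|Y|}$ obey $\sum_{Y\supset B}k_Ye^{|Y|}=O(\ta^2)$, where the sum is over
connected $Y$. Therefore
\[
 (I\circ K)(\Lambda)\le\prod_B\bar I(B)\prod_{B\ {\rm bad}}e^{C(1+\omega_B)^6}\prod_Y(1+k_Y),
\]
which is the upper bound. If no block is bad then $\frac12\le I(B)\le2$. In this case $(I\circ K)(\Lambda)/I(\Lambda)$ is
the partition function of a polymer gas with real activities bounded by $k_Y$. Its logarithm is $O(\ta^2{\sf n})$ by
\cite{KP86}.
\end{proof}

\begin{lemma}\label{lem:lower}
For large $N$,
$\log\mathcal Z+u_k|\Lambda|\ge-{\sf n}\big(v_k+\min_{|\hat y|\le T}\Phi_k+O(\ta^{7/6})\big)$.
\end{lemma}

\begin{proof}
The event $\Omega=\{\omega_B(\psi)\le R/2\text{ for all }B\}$ is an intersection of symmetric convex sets. By the Gaussian
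correlation inequality \cite{Roy}, $-\log P_\Gamma(\Omega)=O(\ta^{20}{\sf n})$. This is the relative entropy of
$\mathbb Q=P_\Gamma(\cdot|\Omega)$. By Anderson's inequality \cite{And},
\[
 \E_\Gamma(e^{(f,\psi)}1_\Omega)=e^{\frac12(f,\Gamma f)}P_\Gamma(\Omega-\Gamma f)\le e^{\frac12(f,\Gamma f)}P_\Gamma(\Omega),
\]
so $\mathbb Q$ is dominated by $\Gamma$. If $|\hat y|\le T+1$, then $y+\psi$ has no bad block on $\Omega$. Since $Z_k>0$,
Jensen's inequality gives
\[
 \log\E_\Gamma Z_k(y+\psi)\ge\log P_\Gamma(\Omega)+\E_{\mathbb Q}\log Z_k(y+\psi).
\]
We apply Lemmas~\ref{lem:transport}--\ref{lem:logZ}, and integrate over $\hat y$ in a ball of radius $\ta$ about the
minimiser. The volume of this ball is independent of $N$.
\end{proof}

\begin{prop}\label{prop:min}
Suppose that $h>0$, that $P$ is differentiable at $h$, and that $\hat M=L^{k/2}M\le T$. Then
\[
 \Phi_k(\hat Me)\le\min_{|\hat y|\le T}\Phi_k+O(\ta^{7/6}).
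\]
\end{prop}

\begin{proof}
As a function of a vector external field, the pressure is radial, so it is differentiable at $he$. By the exponential
Chebyshev inequality, $\bar\varphi\to Me$ in every $L^p$ as $N\to\infty$. Under $\PP$, therefore, $\hat y$ converges in every
$L^p$ to a constant $\hat Me+O(\ta)$.

Let $\PP_{y,\psi}$ and $\PP_\psi$ be marginals of $\PP$. By definition of relative entropy,
\[
 \log\mathcal Z=\E_\PP\big(\log Z_k(y+\psi)+|\Lambda|he\cdot y\big)-\Ent(\PP_{y,\psi}|dy\otimes P_\Gamma).
\]
We compare $dy$ with a standard Gaussian measure. Since $y$ has bounded second moment, the last entropy is at least
$\Ent(\PP_\psi|P_\Gamma)-O(1)$. By domination and \eqref{tail}, $\E_\PP\mathcal E_B=O(\ta^2)$ for large $N$.
Lemma~\ref{lem:logZ} then gives
\[
 \log\mathcal Z+u_k|\Lambda|+\Ent(\PP_\psi|P_\Gamma)
 \le-\E_\PP\big(V_k(\Lambda,y+\psi)-|\Lambda|he\cdot y\big)+O(\ta^2{\sf n}).
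\]
The right-hand side is $O(\ta{\sf n})$, so Lemma~\ref{lem:lower} implies that $\Ent(\PP_\psi|P_\Gamma)=O(\ta{\sf n})$. By
H\"older's inequality, we can replace $y$ by its limit with an error $o(|\Lambda|)$. Lemma~\ref{lem:transport} then evaluates
the right-hand side as $-{\sf n}(v_k+\Phi_k(\hat Me)+O(\ta^{7/6}))$. We drop the non-negative entropy and compare with
Lemma~\ref{lem:lower}.
\end{proof}

We now remove the hypothesis $\hat M\le T$. Since $\xi_{3,j}\ge\frac12\ta_j$ and the other coefficients of $\Phi_j$ are
$O(\ta_j)$, there is $T_0$ such that $\Phi_j(\hat y)\ge\ta_j$ for $|\hat y|\ge T_0$ and all $j\le k$.

Invariance of Lebesgue measure under a common shift of all spins gives
\[
 \big\langle\big(\tfrac34a_0|\varphi_0|^4+g_0|\varphi_0|^2+\nu_0\big)\,e\cdot\varphi_0\big\rangle=h .
\]
Here $g_0,\nu_0,h=O(a)$, and $\varphi_0-\bar\varphi$ has bounded moments by Gaussian domination. Thus $M^5\le O(1+M^4)$, and
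we may assume that $M\le T_0$.

Take $T=L^{1/2}T_0$. If $L^{(j-1)/2}M\le T_0$, then Proposition~\ref{prop:min} applies at scale $j$. Since $\Phi_j(0)=0$, it
gives $L^{j/2}M\le T_0$ when $a$ is small. By induction, whenever $h>0$ is a point of differentiability,
\begin{equation}\label{eos}
 \hat M\le T_0,\qquad\Phi_k(\hat Me)\le\min\Phi_k+O(\ta_k^{7/6}).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:M} and Corollary~\ref{cor:M}}\label{sec:pfM}

\begin{proof}[Proof of Theorem~\ref{thm:M}]
Let $c>0$ be small, and let $k(\gamma)$ be the largest $k$ with $L^k\ta_k^{p_2-1}|\gamma|\le c$. By \eqref{diff}, for large
$k\le k(\gamma)$ the real points of $\U_k$ with $g=g_c+\gamma$ form an interval of values of $\nu$. On this interval,
$\xi_{1,k}$ is increasing and takes every value allowed by the polydisc.

For $\gamma\ne0$, define $\nu_*(g)$ to be the point of the interval for $k(\gamma)$ at which $\xi_{1,k(\gamma)}=0$. Set
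$\nu_*(g_c)=\nu_c$. By \eqref{diff}, \eqref{limits} and Lemma~\ref{lem:asy}, $\nu_*(g)=\nu_c-\kappa\gamma+o(|\gamma|)$. For large
$k\le k(\gamma)-s_1$, the point $(g,\nu_*(g))$ lies in $\frac12\U_k$ by \eqref{nest}. There, $\xi_{1,k}=O(\ta_k^2)$, by solving
\eqref{flow} backwards.

Now let $k$ be the largest integer such that
\[
 k\le k(\gamma)-s_1,\qquad L^{2k}|r|\le c\ta_k,\qquad L^{5k/2}h\le c\ta_k .
\]
Then $k\log L\sim2\Theta$ and $L^{-k/2}\asymp M_0$. Also $(g,\nu)\in\U_k$, and \eqref{diff}, \eqref{limits} and Lemma~\ref{lem:asy}
give
\[
 \xi_{1,k}=L^{2k}A\rho r+o(\ta_k),\qquad
 \xi_{2,k}=L^kA^2\pi_*\xi_{3,k}^{p_2}\gamma+o(\ta_k),\qquad
 \xi_{3,k}\sim\frac{8\pi^2}{{\sf b}\Theta}.
\]
Let $b_2=\frac14\pi_*(8\pi^2/{\sf b})^{p_2}$. In the original normalisation of the field, and for $y=O(M_0)$,
\[
 L^{-3k}\Phi_k(L^{k/2}A^{-1/2}ye)=\mathcal F(y)+o(M_0^6/\Theta).
\]
The theorem now follows from \eqref{eos}, uniformly over the $h>0$ at which $P$ is differentiable. These are dense, and $M$ is
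right-continuous in $h$, so it follows for all $h\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:M}]
In cases (ii) and (iii), $\mathcal F$ is asymptotic on the scale $M_0$ to a polynomial with a unique non-negative minimiser. In
(ii) we have $r\sim t$, $\Theta\sim\frac14\log|t|^{-1}$ and $M^4\sim\rho|r|\Theta/(6b_3)$. In (iii) we have
$\Theta=\frac15\log h^{-1}$ and $M^5\sim h\Theta/(6b_3)$.

For (i), fix a small $\epsilon$ and let $|r/r_\gamma-1|\le\epsilon$. Then $\Theta\sim\Theta_\gamma$, and for $y=O(M_\gamma)$,
\[
 \mathcal F(y)=\frac{b_3}{\Theta_\gamma}y^2(y^2-M_\gamma^2)^2+\frac\rho2(r-r_\gamma)y^2+o(M_\gamma^6/\Theta_\gamma).
\]
By Theorem~\ref{thm:M}, $M/M_\gamma$ is within $O(\epsilon)+o(1)$ of $\{0,1\}$ throughout this window. It is near $1$ in the left
quarter of the window and near $0$ in the right quarter. Let $\nu_1(g)$ be the supremum of the points of the window at which
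$M>\frac12M_\gamma$. The oscillation of $M$ at $\nu_1(g)$ is $(1+O(\epsilon)+o(1))M_\gamma$. Finally, let $\epsilon\to0$ slowly as
$\gamma\uparrow0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:G}(i)}\label{sec:pfGi}

\subsection{Spins}

Let $F$ be a smooth function of the spins in a cube $Q$ centred at $0$. We assume that $F$ and its derivatives are bounded, that
$\sum_y|\varphi_y||\partial_{\varphi_y}F|$ is bounded, and that $F$ is invariant under $O(n)$ and the symmetries of the cube. Let
$F_y$ and $Q_y$ be translates. Let $P_N(\epsilon;g,\nu)$ be the finite-volume pressure at $h=0$ with the additional weight
$e^{\epsilon\sum_yF_y}$. The identity obtained by scaling all spins shows that $\langle|\varphi_0|^6\rangle$ is bounded, uniformly
in $N$ and in $(\epsilon,g,\nu)$ near $(0,g_c,\nu_c)$. In particular, $P_N$ is uniformly Lipschitz in $(g,\nu)$.

We claim that there are numbers $\phi_N$ such that
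\begin{equation}\label{claim}
 \limsup_{N\to\infty}\big|P_N(\epsilon;g_c,\nu_c)-P_N(0;g_c,\nu_c)-\epsilon\phi_N\big|=O(|\epsilon|^{6/5}).
\end{equation}
To prove this, take $m=0$ and write the perturbed $Z_0$ as $(I_0\circ K_0)(\Lambda)$, with
\[
 K_0(X)=I_0(X)\sum_{S:\,\bigcup_{y\in S}Q_y=X}\ \prod_{y\in S}(e^{\epsilon F_y}-1).
\]
This $K_0$ has the required locality, symmetry and factorisation. There are at most $2^{|X|}$ terms, and each has at least
$|X|/|Q|$ factors. Also, $I_0(X)$ is at most $2^{|X|}$ in both regulator norms \cite[Proposition~2.2]{BS4}. Thus $K_0$ is
holomorphic for small $\epsilon$, with $\|K_0\|_{\mathcal W_0}=O(|\epsilon|)$.

By \eqref{flow} and Theorem~\ref{thm:step}(i), one RG step has derivative at most $2L^2$ in the norm $\max_i|\xi_i|+B\|K\|$, for a
large constant $B$. The flow is therefore in the domain up to scale $j$ if $|\epsilon|\le cL^{-5j/2}$. On this disc, $u_{j+1}-u_j$
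is holomorphic and $O(L^{-3j})$. Choose $k$ so that $|\epsilon|$ is comparable with, and at most, $\frac12cL^{-5k/2}$. Let
$\phi_N=-\partial_\epsilon u_{N-1}|_{\epsilon=0}$. By the Cauchy estimates,
\[
 |u_k(\epsilon)-u_k(0)+\epsilon\phi_N|
 \le\sum_{j<k}O(\epsilon^2L^{2j})+\sum_{j\ge k}O(|\epsilon|L^{-j/2})=O(|\epsilon|^{6/5}).
\]

Since $L^{-3k}\asymp|\epsilon|^{6/5}$, it remains to show that $\log\mathcal Z+u_k|\Lambda|=O({\sf n})$ for real $\epsilon$ and large
$N$. The lower bound follows from Lemma~\ref{lem:lower}, whose proof does not use Gaussian domination. For the upper bound, $y$ has
bounded second moment, so restricting it to a fixed ball at most halves $\mathcal Z$. By Lemma~\ref{lem:pt} and the second bound in
\eqref{Wnorm},
\[
 |(I_k\circ K_k)(\Lambda,y+\psi)|\le O(1)^{\sf n}\prod_Be^{\epsilon_0\tilde\omega_B(\psi)^2},
\]
and we apply \eqref{gauss}. This proves \eqref{claim}.

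The pressure is convex in $\epsilon$, so $\langle F\rangle$ lies between its difference quotients at $\pm\epsilon$. By \eqref{claim}
and the Lipschitz bound, $\langle F\rangle_{g_N,\nu_N,N}-\phi_N\to0$ for every sequence $(g_N,\nu_N)\to(g_c,\nu_c)$. Any two such
sequences therefore give asymptotically equal values of $\langle F\rangle$.

We take for $F$ a smooth truncation of $n^{-1}\varphi_0\cdot\varphi_x$, averaged over the symmetries of the cube. The truncation can be
removed using the sixth-moment bound. Hence any two sequences give asymptotically equal values of $G_{N;x}$. By \eqref{bls}, a sequence
which moves slowly enough along the reference curve gives the limit $G_x^c$. So every sequence does. \qed

\subsection{Polymers}

The argument follows \cite[Section~2.1]{BBS-2pt}. Let $g=g_c$ and $\nu_c<\nu'<\nu$, with $\nu$ close to $\nu_c$. For $u\ge0$ we have
$au^3+gu^2\ge-g^2u/(4a)$, so the weight of a walk is at most $e^{g^2T/(4a)}$. Therefore $c_{T,N}(x)\to c_T(x)$ boundedly on compact
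$T$-intervals. Moreover,
\[
 \int_S^\infty c_{T,N}(x)e^{-\nu T}dT\le e^{-(\nu-\nu')S}\chi_N(g_c,\nu'),
\]
and $\chi_N(g_c,\nu')$ is bounded by Theorem~\ref{thm:chi}. It follows that $G_x(g_c,\nu)=\int_0^\infty c_T(x)e^{-\nu T}dT$. As
$\nu\downarrow\nu_c$, the left-hand side tends to $G_x^c$ by Theorem~\ref{thm:chi}. The right-hand side tends to
$\int_0^\infty c_T(x)e^{-\nu_cT}dT$ by monotone convergence. \qed

\end{document}
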